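\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{construction}[thm]{Construction}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\ev}{ev}

\title{A Milnor--Wood inequality for Lagrangian links, and sharp thresholds for displacement and packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for all values of the parameters, when the Mak--Smith Lagrangian link in $S^2\times S^2$ can be displaced from itself or from one of its components. We also compute Lagrangian packing numbers for the product of a circle with an equator. Both results come from a sharp inequality of Milnor--Wood type for disjoint Lagrangian tori in a ruled surface.
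\end{abstract}

\section{Introduction}

Whether a collection of circles in a surface can be made disjoint by Hamiltonian isotopies is decided by counting area. Now multiply each circle by the equator of a sphere. The resulting Lagrangian tori enclose no volume, and there is more room to move them. When the sphere is very small, Floer theory shows that the area count survives. When it is large, explicit constructions show that it fails. The quantitative problem is to locate the transition, and the known obstructions and constructions do not meet.

In this paper we improve both until they agree. The answer is that the area count remains valid after a correction proportional to an Euler characteristic.

We write $S^2_A$ for the sphere of area $A$ and $K_a\subset S^2_{2a}$ for the equator. Throughout, $\Sigma$ is a closed connected surface of genus $g$ and area $b$, and $D_B\subset\Sigma$ is a disk of area $B$. We set
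\[X=\Sigma\times S^2_{2a},\qquad T_B=\partial D_B\times K_a .\]

\subsubsection*{Problem I: Displacing Lagrangian Links}

Let $\underline L_{B,C}\subset S^2_{2B+C}$ be two circles which bound disjoint disks of area $B$, with an annulus of area $C$ between them. The following is known about the link $\underline L_{B,C}\times K_a$.
\begin{description}
\item[Obstruction {\cite{MS}}:] If $a\le B-C$, neither component can be displaced from the link.
\item[Construction {\cite{HM}}:] If $a>2(B-C)$, a component can be displaced from the link. If $a>B$, the whole link can be displaced from itself. The second statement is an observation of Dimitroglou Rizell, using the probes of \cite{McD11}.
\end{description}
We solve both displacement problems completely.

\begin{thm}\label{t:link}
Let $a,B,C>0$.
\begin{enumerate}[label=(\roman*)]
\item A component of $\underline L_{B,C}\times K_a$ is Hamiltonian displaceable from $\underline L_{B,C}\times K_a$ if and only if $a>\min\{B,\,2(B-C)\}$.
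\item The link $\underline L_{B,C}\times K_a$ is Hamiltonian displaceable from itself if and only if $a>\min\{B,\,2B-C\}$.
\end{enumerate}
\end{thm}

So the two constructions in \cite{HM} are together optimal for (i), and rigidity persists up to twice as far as \cite{MS} shows. The threshold $2B-C$ in (ii) needs both a new obstruction and a new construction.

\subsubsection*{Problem II: Packing Lagrangian Tori}

The \emph{packing number} of $T_B$ is the supremum of the number of pairwise disjoint images of $T_B$ under Hamiltonian diffeomorphisms of $X$. For $g=0$ and $2a<b$, $2B\le b$, the state of the art is as follows.
\begin{description}
\item[Obstruction {\cite[Theorem C]{PS}}:] In the form given in \cite{BK}: if $k\ge2$ and $(k+1)(B-a)>b-2a$, the packing number is at most $k$.
\item[Construction {\cite{BK}}:] If $B<a$ and $(a-B)/(b-2a)$ is irrational, the packing number is infinite.
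\end{description}
The upper bound diverges as $B$ decreases to $a$, and finiteness in the critical case $B=a$ is left open in \cite{BK}. Our main theorem covers the whole range $a\le B$, in every genus.

\begin{thm}\label{t:main}
Let $0<a\le B<b$, with $B\le b/2$ if $g=0$, and let $N\geq 2$. If $X$ contains $N$ pairwise disjoint Hamiltonian images of $T_B$, then
\begin{equation}\label{eq:MW}
NB<b+\frac a2\,(N+2g-2).
\end{equation}
Conversely, \eqref{eq:MW} implies that such images exist in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $N\ge3$ and $B\ge(2g+3)a/2$;
\item $g=0$ and $N\le4$.
\end{enumerate}
\end{thm}

Here $N+2g-2$ is minus the Euler characteristic of the complement of $N$ disks in $\Sigma$. In effect that complement is allowed to have negative area, down to $a/2$ times its Euler characteristic.

\begin{corollary}\label{c:pack}
Let $g=0$ and $a\le B\le b/2$. The packing number of $T_B$ is at most
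\[\left\lceil\frac{2b-2a}{2B-a}\right\rceil-1,\]
with equality whenever $B\ge 3a/2$. In particular, it is finite when $B=a$.
\end{corollary}

By \cite{BK}, the hypothesis $a\le B$ cannot be dropped. For $g=0$ we do not decide whether \eqref{eq:MW} is sufficient when $a\le B<3a/2$ and $N\ge5$.

The obstruction does not use Floer theory in symmetric products, on which \cite{MS,PS} rely. In Section~\ref{s:fiber} we find one ruling of $X$ in which all the tori fiber over disjoint circles. This follows the method of Dimitroglou Rizell, Goodman and Ivrii \cite{DGI} for one monotone torus. Necks are stretched along several tori in \cite{CDR,HK}. Our tori are neither monotone nor integral, and Lemma~\ref{l:excess} takes the place of those assumptions. In Section~\ref{s:MW} we apply the Entov--Polterovich quasimorphism to the holonomy of the ruling, in the spirit of \cite{Ent}. In Section~\ref{s:constr} we construct the packings, by running many copies of the suspension trick of Hicks and Mak \cite{HM} in parallel along a triangulation.

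\subsection{Background: Punctured Curves}\label{s:bg}

Let $L=L_1\sqcup\dots\sqcup L_N$, where $L_i=\phi_i(T_{B_i})$ and $\phi_i\in\Ham(X)$. In Sections~\ref{s:bg}, \ref{s:fiber} and \ref{s:MW} we assume that $a\le B_i<b$, and that $B_i\le b-a$ if $g=0$. Put $F=[\mathrm{pt}\times S^2_{2a}]$. Our assumption gives $b\ge2a$ in genus zero. Hence, for every compatible almost complex structure on $X$, the holomorphic spheres in class $F$ are the fibers of a smooth fibration over a surface of genus $g$ \cite{Gro,McD90}.

We use $\phi_i$ to transport the action-angle coordinates $(q,p)\in T^2\times\RR^2$ centered on $T_{B_i}$. A compatible $J$ on $X\setminus L$ is \emph{adapted} if $J\partial_{q_j}=-|p|\partial_{p_j}$ near each $L_i$. Then $X\setminus L$ has negative cylindrical ends. The closed Reeb orbits are the closed geodesics of the flat tori. They come in $S^1$-families, and none is contractible in $T^*L$.

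By a \emph{curve} we mean a nonconstant finite energy punctured $J$-holomorphic sphere in $X\setminus L$, possibly with no punctures. A curve $u$ compactifies to a surface with boundary on $L$. It has area $\omega(u)>0$ and even Maslov index $\mu(u)$. If it has $s$ punctures, its Fredholm index is $s-2+\mu(u)$ \cite{DGI,HL}. For generic $J$, or a generic path of $J$, moduli spaces of simple curves are regular, and the non-immersed curves have codimension two \cite{OZ}. (The unique continuation argument behind this does not need the critical point to lie where $J$ is perturbed.)

Along a trivial cylinder, a solution of the linearized equation with frequency $\kappa$ has growth rate $\lambda$, where $\lambda(\lambda+1)=\kappa^2$. Solutions that decay at a negative puncture have $\lambda>0$, and therefore have nonzero winding number. This has two standard consequences.
\begin{enumerate}[label=(A\arabic*)]
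\item\label{A1} \cite{Wen} Let $u$ be immersed, with $\mu(u)=2k+2\ge2$. A nonzero normal solution which decays at every puncture has at most $k-1$ zeros. Hence $u$ is regular, and the map recording the $s$ asymptotic geodesics and the images of $k$ distinct marked points is a local diffeomorphism. If $u$ is a plane with $\mu(u)=2$, the normal variation of its one-parameter family is nowhere zero.
\item\label{A2} \cite{Sie,HL} Let $u,u'$ be simple planes asymptotic to covers of the same oriented geodesic. Suppose that $u\neq u'$, or that $u=u'$ and the cover is nontrivial. Then $u'$ meets every plane close to $u$ whose geodesic is different. Indeed, the difference of two distinct strands has nonzero winding number, and moving the geodesic of one strand changes the winding at infinity to zero.
\end{enumerate}

To stretch the neck, fix a nondecreasing function $\rho$ with $\rho=1$ on $[0,1]$ and $\rho(r)=r$ for $r\ge2$. Define $J_n$ on $X$ by replacing $|p|$ with $\rho(n|p|)/n$ near $L$. In the coordinates $(q,\tilde p)=(q,np)$, this is independent of $n$. A sequence of $J_n$-spheres in class $F$ has a subsequence converging to a building \cite{BEHWZ,CM}. Its top level lies in $X\setminus L$, its middle levels in the symplectization, and its bottom level in $T^*L$.

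For primitive $\zeta\in\ZZ^2$, the cylinders $(q_0+\RR\zeta)\times(\tilde p_0+\RR\zeta)$ are holomorphic and foliate $T^*T^2$. We call them \emph{$\zeta$-leaves}. Every finite energy cylinder in the bottom level covers a leaf \cite[Section 4]{DGI}. Two leaves with non-parallel directions have a transverse intersection point.

\subsection{Background: The Entov--Polterovich Quasimorphism}

Let $c$ be the spectral invariant of the fundamental class on $\widetilde{\Ham}(S^2_{2a})$, computed with Hamiltonians of mean zero. It is subadditive and conjugation invariant. Its homogenization $\nu(f)=\lim c(\tilde f^n)/n$ descends to $\Ham(S^2_{2a})$. We use the following properties, in which $H$ is a Hamiltonian of mean zero with time-one map $\varphi_H$.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} $\nu$ is a homogeneous quasimorphism, and $\nu(f)\le c(\tilde f)$ for each lift $\tilde f$ of $f$ \cite{EP}.
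\item\label{Q2} $\nu(\varphi_Hf)\ge\nu(f)+\int_0^1\min H_t\,dt$ for every $f$ \cite{EP}.
\item\label{Q3} If every $H_t$ is constant on $K_a$, then $\nu(\varphi_H)=\int_0^1H_t|_{K_a}\,dt$ \cite{LZ}.
\item\label{Q4} Every $f$ has a lift with $c(\tilde f)+c(\tilde f^{-1})\le a$ \cite{KS}.
\end{enumerate}

\section{Obstruction One: Fibering the Tori}\label{s:fiber}

Define the \emph{excess} of a relative class $\beta$ by
\[e(\beta)=\omega(\beta)-\tfrac a2\,\mu(\beta).\]
Let $F_+$ and $F_-$ be product fibers over a point inside and a point outside $D_B$. The group $H_2(X,T_B)$ is generated by the two halves of a fiber and the two pieces of $\Sigma\times\mathrm{pt}$. Evaluating on these gives
\begin{equation}\label{eq:excess}
e(\beta)=(B-a)\,\beta\cdot F_+\;+\;\bigl(b-B+(2g-1)a\bigr)\,\beta\cdot F_- .
\end{equation}
Both coefficients are nonnegative. For a torus $\phi(T_B)$ we transport $F_\pm$ by $\phi$ and keep the same names.

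\begin{lemma}\label{l:excess}
Suppose that $N=1$. For every adapted $J$, every curve has nonnegative excess.
\end{lemma}

\begin{proof}
We may assume that $L=T_B$. Let $J^0$ be an adapted structure preserving the product splitting of $TX$. The spheres $F_\pm$ are $J^0$-holomorphic, so the lemma holds for $J^0$ by \eqref{eq:excess} and positivity of intersections.

Call a curve \emph{bad} if $e<0$. A bad curve has $\mu\ge2$, and its underlying simple curve is also bad. Suppose that some adapted $J^1$ admits a bad curve. Immersed curves are dense in the universal moduli space of simple curves, and immersed bad curves persist under perturbation by \ref{A1}. So we may take $J^1$ to be generic. Join $J^0$ to $J^1$ by a generic path $J^t$.

Excess is additive over the top level of a building, so a limit of bad curves has a bad component. By compactness, among all bad $J^t$-curves with $t\in[0,1]$ there is one of least area. Among those of least area, choose one with the least number $s$ of punctures, and let $2k+2$ be its Maslov index. Let $\cM$ be the space of pairs $(t,u)$, where $u$ has $k$ marked points and has the same area, Maslov index and asymptotic classes as the chosen curve. By minimality, all these curves are simple.

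Curves in $\cM$ cannot break. In a limit building, the bad component uses all the area, so it is the only nonconstant component of the top level. Since the genus is zero, each connected piece of the lower levels is attached to it at exactly one puncture. Each such piece has at least one negative puncture, because no orbit is contractible. By minimality of $s$ it has exactly one, so it consists of trivial cylinders.

Now consider the evaluation map
\[\ev:\cM\to(S^1)^s\times(X\setminus L)^k,\qquad\dim\cM=s+4k+1 .\]
By \ref{A1}, it is open near an immersed curve with distinct marked points. The non-immersed curves have codimension two, so their image has measure zero. We can therefore choose a value of $\ev$, with $k$ distinct points of $X\setminus L$, whose preimage is nonempty and consists of immersed curves. This preimage is compact by the previous paragraph. By \ref{A1}, it projects to $[0,1]$ by a local diffeomorphism. So the projection is onto, and there is a bad $J^0$-curve. This is a contradiction.
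\end{proof}

Let $N$ be arbitrary and $J$ generic. A simple plane or closed sphere has nonnegative index, so it has $\mu\ge2$, and the same then holds for its covers. Such a curve stays away from all but at most one of the tori. We can fill in the other necks without meeting it, and apply Lemma~\ref{l:excess}. Thus
\begin{equation}\label{eq:planes}
\text{for generic $J$, every plane or closed sphere has $\mu\ge2$ and area at least $a\mu/2$.}
\end{equation}

\begin{lemma}\label{l:broken}
Suppose that $J$ is generic, or that $N=1$. Let $J^{(n)}\to J$ be adapted structures, and consider a limit of $J^{(n)}_n$-holomorphic spheres in class $F$. It is either a sphere in $X\setminus L$, or two planes of area $a$ and Maslov index $2$ joined by a chain of cylinders. At most one of the cylinders lies in the bottom level, and if one does then the others are trivial.
\end{lemma}

\begin{proof}
The components of the building form a tree. Suppose that it has more than one vertex. Then it has at least two extremal vertices. These are planes or closed spheres, so they lie in the top level.

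Each extremal component has $\mu\geq2$ and area at least $a\mu/2$. For generic $J$ this is \eqref{eq:planes}. For $N=1$, Lemma~\ref{l:excess} and $e(F)=0$ show that every top level component has excess zero, which gives the same conclusion.

The total area is $2a$. So there are exactly two extremal components, each has area $a$ and $\mu=2$, and the top level has no other components. They are planes, since closed spheres have Maslov index divisible by $4$. The tree is therefore a chain, and the remaining components are cylinders. No cylinder in the lower levels has two negative ends, so exactly one has two positive ends. The others join orbits in the same class, so they are trivial.
\end{proof}

Suppose that two sequences of fibers, for the same almost complex structures, both have a bottom cylinder in $T^*L_i$. Then
\begin{equation}\label{eq:parallel}
\text{the two cylinders cover leaves with parallel directions.}
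\end{equation}
Otherwise the fibers would intersect for large $n$. They would then coincide, and their common limit would have two bottom cylinders.

\begin{prop}\label{p:fibration}
There are a fibration $\pi:X\to\Sigma'$ by symplectic spheres in class $F$, and pairwise disjoint embedded circles $\gamma_i\subset\Sigma'$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The torus $L_i$ is a circle bundle over $\gamma_i$, and it cuts each fiber over $\gamma_i$ into two disks of area $a$.
\item The nearby fibers on the two sides of $\gamma_i$ are homologous in $X\setminus L_i$ to $F_+$ and $F_-$, in some order.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: families of planes.} Fix a generic adapted $J$. The planes of area $a$ and Maslov index $2$ are simple, since Maslov indices are even. They have index one, so they are immersed. Their moduli space is compact, because by \eqref{eq:planes} an extremal component of a limit uses all the area. By \ref{A1}, the map taking a plane to its asymptotic geodesic is a local diffeomorphism.

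Choose a countable dense subset of $L$. Pass to a subsequence along which the $J_n$-fibers through each of its points converge. By Lemma~\ref{l:broken} and \eqref{eq:parallel}, there is a direction $\zeta_i$ for each $i$ with the following property. The limit through $x\in L_i$ contains two planes, asymptotic to covers of the geodesic through $x$ in the directions $\zeta_i$ and $-\zeta_i$.

Let $\cZ_i^\pm$ be the closure, in the moduli space, of the set of these planes with direction $\pm\zeta_i$. The fibers are embedded, and any two are equal or disjoint. By positivity of intersections, all planes in $\bigcup_i(\cZ_i^+\cup\cZ_i^-)$ are embedded, and any two distinct ones are disjoint.

Let $\theta$ be a geodesic on $L_i$ with direction $\zeta_i$. By density and compactness, there is a plane $u\in\cZ_i^+$ over $\theta$ which is a limit of planes of $\cZ_i^+$ over other geodesics. By \ref{A2} and disjointness, $u$ is the only plane of $\cZ_i^+$ over $\theta$, and it covers $\theta$ once. The same holds for $\cZ_i^-$. So $\cZ_i^\pm$ is a smooth family $\{u_\theta^\pm\}_{\theta\in S^1}$ of disjoint embedded planes. By \ref{A1}, it sweeps out a smoothly embedded open solid torus.

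\emph{Step 2: smoothing.} Split the coordinates near $L_i$ into components $(q^\parallel,p^\parallel)$ along $\zeta_i$ and $(q^\perp,p^\perp)$ across it. Near its puncture, $u^\pm_\theta$ is a graph
\[q^\perp=\theta+\xi^\pm,\qquad p^\perp=|p^\parallel|\,\eta^\pm\qquad\text{over }\{\pm p^\parallel>0\}.\]
The functions $\xi^\pm,\eta^\pm$ of $(\theta,q^\parallel,\log|p^\parallel|)$ decay exponentially, with all derivatives, as $|p^\parallel|\to0$. Cut them off on an interval of length one in $\log|p^\parallel|$, sufficiently far down the end.

The perturbation is $C^1$-small in cylindrical coordinates. Hence the planes remain symplectic, and the families remain embedded and disjoint. The two modified planes over $\theta$ now agree near $L_i$ with the two halves of the leaf $\{q^\perp=\theta,\ p^\perp=0\}$. Together with the geodesic they form a smooth symplectic sphere in class $F$, whose halves have area $a$.

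As $\theta$ varies, these spheres foliate a hypersurface $Y_i\cong S^1\times S^2$ containing $L_i$. The $Y_i$ are pairwise disjoint. Choose a compatible almost complex structure on $X$ for which all these spheres are holomorphic. Let $\pi$ be its fibration, and put $\gamma_i=\pi(Y_i)$. This proves (i).

\emph{Step 3: linking.} Fix $i$ and forget the other tori. Choose $J^1$, adapted to $L_i$ alone, for which the halves of the spheres in $Y_i$ are holomorphic. Near $L_i$ these spheres are leaves, so they are $J^1_n$-holomorphic for all large $n$. Join $J^1$ by a path $J^t$ to the transported split structure $J^0$ of Lemma~\ref{l:excess}.

Lemma~\ref{l:broken} applies to every convergent sequence of members of this path. So for large $n$ and all $t$, the $J^t_n$-fiber through a fixed point of $L_i$ is $C^1$-close there to a leaf. The direction of this leaf lies in a finite set, since area bounds the length of an asymptotic geodesic. By continuity, it is $\pm\zeta_i$ for all $t$.

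Choose points $x_\pm$ with $\tilde p^\parallel=0$ and $\tilde p^\perp=\pm1$. By \eqref{eq:parallel}, the bottom cylinder of a limit of fibers through $x_\pm$ covers the $\zeta_i$-leaf through $x_\pm$. That leaf misses the zero section. So for large $n$ and all $t$, the $J^t_n$-fibers through $x_\pm$ are disjoint from $L_i$. Their classes in $H_2(X\setminus L_i)$ are then independent of $t$. At $t=0$ they are the classes of $F_+$ and $F_-$. At $t=1$ they are the classes of the two push-offs of a sphere of $Y_i$. This proves (ii).
\end{proof}

\section{Obstruction Two: The Milnor--Wood Inequality}\label{s:MW}

The constant $a/2$ enters through the next estimate. It combines \ref{Q4} with a commutator identity going back to Bavard \cite{Bav}.

\begin{lemma}\label{l:defect}
For all $f,h\in\Ham(S^2_{2a})$ we have $\nu(fh)\ge\nu(f)+\nu(h)-a/2$.
\end{lemma}

\begin{proof}
With the lift from \ref{Q4}, any commutator satisfies $c([\tilde f,\tilde h])\le c(\tilde f)+c(\tilde f^{-1})\le a$. By subadditivity and \ref{Q1}, $\nu$ is at most $na$ on a product of $n$ commutators. In any group, $f^{2n}h^{2n}(fh)^{-2n}$ is such a product \cite[Lemma 2.24]{Cal}. Since $\nu$ is a homogeneous quasimorphism,
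\[2n\bigl(\nu(f)+\nu(h)-\nu(fh)\bigr)\le na+O(1).\]
Now let $n\to\infty$.
\end{proof}

Fix $\pi$ as in Proposition~\ref{p:fibration}. The $\omega$-orthogonal complements of the fibers define a connection with holonomy in $\Ham(S^2_{2a})$. For a region $\Omega\subset\Sigma'$, put
\[v(\Omega)=\frac1{2a}\int_{\pi^{-1}\Omega}\frac{\omega^2}2 .\]
This is additive, and $v(\Sigma')=b$. If $\Omega$ is a disk, let $\varphi_\Omega$ be the holonomy around its boundary, and define
\[A(\Omega)=v(\Omega)+\nu(\varphi_\Omega).\]
This does not depend on the base point, because $\nu$ is conjugation invariant.

In a fiberwise symplectic trivialization over a disk $\Omega$, we can write $\omega=\omega_{S^2}+d\Theta$. Here $\Theta$ is a one-form on $\Omega$ with values in functions on the fiber. Along the boundary, $\Theta=H_t\,dt$. The Hamiltonian $H$ generates $\varphi_\Omega$. By Stokes' theorem, the section $\Omega\times\{y\}$ has area $\int H_t(y)\,dt$, and the mean value of $H$ is $v(\Omega)$.

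\begin{lemma}\label{l:holonomy}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For every disk $\Omega$ and every $f\in\Ham(S^2_{2a})$, we have $v(\Omega)+\nu(\varphi_\Omega f)>\nu(f)$.
\item Each $\gamma_i$ bounds a disk $W_i$ with $A(W_i)=B_i$. If $g=0$, the complementary disk has $A=b-B_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Parametrize $\Omega$ by a square with coordinates $(s,t)$. Trivialize by parallel transport, first along $\{s=0\}$ and then in the $s$ direction. Then we may take $\Theta=H(s,t,y)\,dt$ with $H(0,\cdot,\cdot)=0$. We have
\[\omega^2=2\,\partial_sH\;ds\wedge dt\wedge\omega_{S^2},\]
so $\partial_sH>0$. Thus $\varphi_\Omega$ is generated by the strictly positive Hamiltonian $H(1,\cdot,\cdot)$, whose mean is $v(\Omega)$. Apply \ref{Q2}.

(ii) The map $\pi_1(L_i)\to\pi_1(X)=\pi_1(\Sigma')$ is trivial, so $\gamma_i$ bounds a disk $W$. In a trivialization over $W$, the torus $L_i$ is a loop of oriented equators. The group $\Ham(S^2_{2a})$ acts transitively on oriented equators, with connected stabilizer. So this loop is the image of $K_a$ under a loop in $\Ham(S^2_{2a})$. After multiplying by a full rotation preserving $K_a$ if necessary, the latter loop is contractible. We may therefore choose the trivialization so that $L_i=\partial W\times K_a$.

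Since $L_i$ is Lagrangian, each $H_t$ is constant on $K_a$. For $y\in K_a$, the section $u=W\times\{y\}$ has Maslov index $2$. By \ref{Q3},
\[A(W)=\int H_t|_{K_a}\,dt=\omega(u)=e(u)+a .\]
By Proposition~\ref{p:fibration}(ii), the pair $(u\cdot F_+,u\cdot F_-)$ is $(1,0)$ or $(0,1)$. If $g=0$, the two sides of $\gamma_i$ realize the two cases, and \eqref{eq:excess} gives the values $B_i$ and $b-B_i$. If $g\ge1$, then $u\cdot F_-=0$, since this number is the degree of a map $S^2\to\Sigma/D_{B_i}$. Now \eqref{eq:excess} gives $A(W)=B_i$.
\end{proof}

\begin{prop}\label{p:MW}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If a disk $W$ lies in the interior of a disk $W'$, then $A(W)<A(W')$.
\item If $W_1,\dots,W_m\subset\Sigma'$ are pairwise disjoint disks and $m\ge2$, then
\[\sum_{j=1}^mA(W_j)<b+\frac a2\,(m+2g-2).\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) Cut the annulus $W'\setminus W$ along an arc to obtain a disk $\Omega$. With suitable base paths, $\varphi_{W'}=\varphi_\Omega\varphi_W$. Also $v(W')=v(\Omega)+v(W)$. Apply Lemma~\ref{l:holonomy}(i).

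(ii) Cut $\Sigma'\setminus\bigcup_jW_j$ along arcs to obtain a disk $\Omega$. Reading off its boundary gives, with suitable base paths,
\[\varphi_{W_m}^{-1}=\varphi_\Omega f,\qquad f=\varphi_{W_1}\cdots\varphi_{W_{m-1}}\,[f_1,h_1]\cdots[f_g,h_g].\]
Write each commutator as the product of $f_k$ and $h_kf_k^{-1}h_k^{-1}$. The values of $\nu$ on these two elements cancel. Then $f$ has $m-1+2g$ factors, and Lemma~\ref{l:defect} gives
\[\nu(f)\ge\sum_{j<m}\nu(\varphi_{W_j})-\frac a2\,(m+2g-2).\]
By Lemma~\ref{l:holonomy}(i), $v(\Omega)-\nu(\varphi_{W_m})>\nu(f)$. Combine these two inequalities with $v(\Omega)=b-\sum_jv(W_j)$.
\end{proof}

\begin{proof}[Proof of the obstruction in Theorem~\ref{t:main}]
Take $B_i=B$ for all $i$. Lemma~\ref{l:holonomy}(ii) gives disks $W_i$ with disjoint boundaries and $A(W_i)=B$. By Proposition~\ref{p:MW}(i), no two of them are nested. If two of them cover $\Sigma'$, then $g=0$ and the complement of one lies inside the other. This gives $b-B<B$, contrary to our assumption. So the $W_i$ are pairwise disjoint, and Proposition~\ref{p:MW}(ii) is \eqref{eq:MW}.
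\end{proof}

\section{Construction: Packing Along a Triangulation}\label{s:constr}

\subsection{Three equators}

The following lemma is a version of the suspension construction of \cite{HM}, written as a single Hamiltonian flow.

\begin{lemma}\label{l:three}
Let $\cA,\cB,\cC\subset\Sigma$ be compact sets. Let $\psi^t$ be the flow of a function $H:\Sigma\to\RR$ with $\max H-\min H<a/2$. Suppose that
\[\cA\cap\cB=\emptyset,\qquad\cC\cap\cA=\emptyset,\qquad\cC\cap\psi^1(\cB)=\emptyset .\]
Then $\cC\times K_a$ is Hamiltonian displaceable from $(\cA\cup\cB)\times K_a$.
\end{lemma}

\begin{proof}
On $S^2_{2a}$ minus its poles, use coordinates $(\theta,z)\in\RR/4\ZZ\times(-a/4,a/4)$, with area form $d\theta\wedge dz$. The circle $K_a=\{z=0\}$ is an equator. So are the closures $K'$ of $\{\theta=0,2\}$ and $K''$ of $\{\theta=1,3\}$.

After adding a constant to $H$, we have $\max|H|<a/4$. Choose a function $\tau(\theta)$ with
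\[\tau(0)=\tau(2)=0,\qquad\tau(1)=\tau(3)=-1,\qquad\max|H|\cdot\max|\tau'|<a/4 .\]
Regard $\tau$ as a function on the sphere, cut off sufficiently near the poles. The flow of $H(x)\tau(y)$ preserves both factors of this product. Its time-one map $\Psi$ therefore satisfies
\[\Psi\bigl(x,(\theta,0)\bigr)=\bigl(\psi^{\tau(\theta)}(x),\,(\theta,\pm H(x)\tau'(\theta))\bigr).\]
So $\Psi(\cC\times K_a)$ meets $\Sigma\times K'$ only in $\cC\times K'$. It meets $\Sigma\times K''$ only in $\psi^{-1}(\cC)\times K''$. Hence it is disjoint from $(\cA\times K')\cup(\cB\times K'')$.

The last set is a Hamiltonian image of $(\cA\cup\cB)\times K_a$. To see this, apply one rotation of the sphere over a neighborhood of $\cA$ and another over a disjoint neighborhood of $\cB$, cutting off their Hamiltonians in the $\Sigma$ factor.
\end{proof}

\subsection{Arranging the disks}

We need a triangulation of $\Sigma$, with multiple edges allowed, in which each triangle has one vertex of each of three colors. Call a triangle \emph{positive} or \emph{negative} according to the cyclic order of its colors. Adjacent triangles have opposite signs. If there are $N$ vertices $v_1,\dots,v_N$, then Euler's formula shows that there are
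\[d=N+2g-2\]
positive triangles. Let $n_j$ be the number of positive triangles at $v_j$.

For $N=3$, divide the Riemann sphere into two triangles with vertices $0,1,\infty$. Pull this back to the genus $g$ curve $y^{2g+1}=x(x-1)$. There are three vertices, each with $n_j=2g+1$.

For $j=4,\dots,N$ in turn, slit an edge $v_{j-2}v_{j-1}$ and insert two triangles which share a new vertex $v_j$. Color $v_j$ by $j$ modulo $3$. The new vertex starts with $n_j=1$, and each vertex is an endpoint of at most two later slits. Hence
\begin{equation}\label{eq:degrees}
n:=\max_jn_j\le2g+3,\qquad\text{and }n\le2\text{ if $g=0$ and $N\le4$.}
\end{equation}

\begin{construction}\label{c:disks}
Let $N\geq3$. Suppose that $na/2\le B$ and that \eqref{eq:MW} holds. Then there are sets $\cA,\cB,\cC$ and a function $H$ as in Lemma~\ref{l:three}, where each set is a disjoint union of closed disks of area $B$. There is one disk for each vertex $v_j$. It belongs to $\cC$, $\cA$ or $\cB$ according as $j\equiv1$, $2$ or $0$ modulo $3$.
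\end{construction}

\begin{proof}
We name the three colors $\cA,\cB,\cC$. By \eqref{eq:MW}, we can choose $0<s<s'<a/2$ and $\eps>0$ with
\[N(B+\eps)=b+ds .\]
Let $Q_j$ be the closed cell dual to $v_j$. Cells of the same color are disjoint. A positive triangle $\Delta$ gives a vertex $x_\Delta$ of the dual graph. It also gives the dual edge $e_\Delta$ at $x_\Delta$ which separates an $\cA$-cell from a $\cB$-cell. The third cell at $x_\Delta$ is a $\cC$-cell. Choose disjoint disks $Z_\Delta$, each bisected by $e_\Delta$ and meeting no other edge.

By Moser's theorem, we may prescribe the areas as follows.
\begin{itemize}
\item Each $\cA$-cell and each $\cB$-cell has area $B+\eps$.
\item A $\cC$-cell $Q_j$ has area $B+\eps-n_js$.
\item Each half of each $Z_\Delta$ has area $s'$.
\end{itemize}
This is possible because $n_js<n_js'<B$. The total area is $b$, because the numbers $n_j$ of the $\cC$-cells add up to $d$.

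Take polar coordinates $(r,\vartheta)\in[0,2s']\times\RR/\ZZ$ on $Z_\Delta$, where $r$ is the enclosed area. Arrange that the ray $\vartheta=0$ runs along $e_\Delta$ towards $x_\Delta$, and that the $\cB$-cell is $\{1/2\le\vartheta\le1\}$. Since all the $\Delta$ are positive, these coordinates all induce the same orientation of $\Sigma$.

Choose $f:[0,2s']\to[0,1/2)$, constant near $0$ and vanishing near $2s'$, with $\int f=s$. Define $\psi^1(r,\vartheta)=(r,\vartheta-f(r))$ on every $Z_\Delta$, and extend by the identity. This is the time-one map of the function $H=\pm\int_r^{2s'}f$, with the same sign on every $Z_\Delta$. Thus $\max H-\min H=s<a/2$.

The map $\psi^1$ pushes area $s$ of the $\cB$-cell into the $\cA$-cell. In doing so it vacates the region
\[G_\Delta=\{1-f(r)\le\vartheta\le1\},\]
which also has area $s$. For a $\cC$-cell $Q_j$, let $\Gamma_j$ be the union of $Q_j$, the $n_j$ regions $G_\Delta$ with $v_j\in\Delta$, and the arcs of $e_\Delta$ joining $x_\Delta$ to $Z_\Delta$. The sets $\Gamma_j$ are compact, connected and pairwise disjoint, and each has area $B+\eps$. They miss the interiors of the $\cA$-cells. They also miss the images under $\psi^1$ of the interiors of the $\cB$-cells.

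Choose a closed disk of area $B$ in the interior of each $\cA$-cell and each $\cB$-cell. These form $\cA$ and $\cB$. The $\Gamma_j$ have pairwise disjoint connected open neighborhoods which miss $\cA\cup\psi^1(\cB)$. Each neighborhood has area greater than $B$, so it contains a closed disk of area $B$. These disks form $\cC$.
\end{proof}

\subsection{Application}

\begin{proof}[Proof of the converse in Theorem~\ref{t:main}]
If $g=0$ and $N=2$, then \eqref{eq:MW} reads $2B<b$, and two disjoint disks suffice. In all other cases, \eqref{eq:degrees} and the hypotheses give $na/2\le B$. Apply Lemma~\ref{l:three} to Construction~\ref{c:disks}, and let $\Phi$ be the displacing diffeomorphism. The components of
\[(\partial\cA\cup\partial\cB)\times K_a\qquad\text{and}\qquad\Phi(\partial\cC\times K_a)\]
are $N$ pairwise disjoint tori. Each is a Hamiltonian image of $T_B$, since any two disks of area $B$ in $\Sigma$ are Hamiltonian isotopic.
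\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:pack}]
For $g=0$, inequality \eqref{eq:MW} is equivalent to $N<(2b-2a)/(2B-a)$. The right-hand side is at least $2$, so the case $N=1$ is consistent with the formula. For $N\ge2$, apply Theorem~\ref{t:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:link}]
Here $g=0$ and $b=2B+C$, and both components of the link are Hamiltonian images of $T_B$.

Suppose first that $a>B$. In the moment rectangle $[0,b]\times[0,2a]$, take the probe starting at $(0,a+B)$ in direction $(1,-1)$, and its image under the central symmetry. These probes are disjoint and have length greater than $2B$. Each reaches one component of the link at distance $B$. By \cite{McD11}, each component can be displaced within a small neighborhood of its probe. This displaces the whole link, as noted in \cite{HM}.

Now let $a\le B$. Displacing one component from the link produces three disjoint images of $T_B$. Displacing the whole link produces four. Inequality \eqref{eq:MW} reads
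\[a>2(B-C)\quad\text{for }N=3,\qquad\qquad a>2B-C\quad\text{for }N=4 .\]
This proves that the stated conditions are necessary.

Conversely, suppose that the relevant inequality holds. By \eqref{eq:degrees}, Construction~\ref{c:disks} applies. For both $N=3$ and $N=4$, the set $\cA\cup\cB$ consists of two disjoint disks of area $B$. Its boundary is therefore Hamiltonian isotopic to $\underline L_{B,C}$. For $N=3$, the set $\cC$ is one disk of area $B$, and Lemma~\ref{l:three} proves (i). For $N=4$, the set $\cC$ consists of two disjoint disks of area $B$. So $\partial\cC$ is also Hamiltonian isotopic to $\underline L_{B,C}$, and Lemma~\ref{l:three} proves (ii).
\end{proof}

\end{document}
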